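# Uniqueness, nondegeneracy and sharp stability for the extremals of the Stein–Weiss inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1983 Lieb proved that the Stein–Weiss inequality with nonnegative weight exponents has extremals. We prove that they are unique up to symmetries and nondegenerate throughout his range: in every dimension, for every order of the Riesz potential, and for all exponents. We deduce a stability inequality with the optimal power of the distance. The main new tool is a Perron–Frobenius theorem for the second singular value, which does not require total positivity.

## 1. Introduction

Let $d\ge1$, $0<s<d$, and $If(x)=|S^{d-1}|^{-1}\int_{\mathbb R^d}|x-y|^{s-d}f(y)\,dy$. All functions are real. Assume

$$1<p<q<\infty,\qquad \alpha<\frac d{p'},\qquad \beta<\frac dq,\qquad \frac1p-\frac1q=\frac{s-\alpha-\beta}{d},\tag{1.1}$$

$$\alpha\ge0,\qquad\beta\ge0.\tag{1.2}$$

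The Stein–Weiss inequality [SW], with its best constant $\mathcal C$, is

$$\|Tf\|_q\le\mathcal C\|f\|_p,\qquad Tf=|x|^{-\beta}I(|x|^{-\alpha}f).\tag{1.3}$$

For $\alpha=\beta=0$ it is the Hardy–Littlewood–Sobolev inequality. In the form $\||x|^{-\beta}u\|_q\lesssim\||x|^\alpha D^su\|_p$, it is the Sobolev endpoint of the weighted Gagliardo–Nirenberg inequalities of Duarte and Silva [DS], from which they derive the intermediate cases.

The inequality is invariant under the group $\mathcal G$ generated by the dilations $f\mapsto\rho^{d/p}f(\rho\,\cdot)$ and, when $\alpha=\beta=0$, the translations. Put

$$a=p'-1,\qquad b=q-1,\qquad\sigma=\frac dq-\beta,\qquad\tau=\frac d{p'}-\alpha .$$

Then $ab>1$, $\sigma,\tau>0$ and $\sigma+\tau=d-s$.

Lieb [Lb] proved that extremals exist under (1.1)–(1.2). He also proved that, up to a constant factor and the action of $\mathcal G$, each has the form $f_0=(|x|^{-\alpha}v)^a$, where $u,v$ are positive, radial, nonincreasing, and satisfy

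$$u=I\big(|x|^{-\alpha p'}v^a\big),\qquad v=I\big(|x|^{-\beta q}u^b\big),\qquad\int|x|^{-\beta q}u^q\,dx<\infty.\tag{1.4}$$

In general no formula for them is known. Fix one such extremal $f_0$, with its pair $(u,v)$.

**Theorem 1.** *Assume (1.1)–(1.2).*

*(i) The set of extremals of (1.3) is $\mathcal E=\{c\,\gamma f_0:\ c\ne0,\ \gamma\in\mathcal G\}$.*

*(ii) Suppose that $|x|^{-\beta}\phi\in L^q$, $|x|^{-\alpha}\psi\in L^{p'}$, and*
$$\phi=aI\big(|x|^{-\alpha p'}v^{a-1}\psi\big),\qquad\psi=bI\big(|x|^{-\beta q}u^{b-1}\phi\big).$$
*Then $(\phi,\psi)$ is a linear combination of $(x\cdot\nabla u+\sigma u,\ x\cdot\nabla v+\tau v)$ and, only when $\alpha=\beta=0$, the pairs $(\partial_ju,\partial_jv)$.*

**Theorem 2.** *Assume (1.1)–(1.2). There is $c>0$ such that*
$$\mathcal C-\|Tf\|_q\ \ge\ c\,\operatorname{dist}_{L^p}(f,\mathcal E)^{\max(2,p)}\qquad\text{whenever }\|f\|_p=1 .$$
*The exponent $\max(2,p)$ cannot be lowered.*

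**Theorem 3.** *Assume (1.1). Up to dilation, (1.4) has at most one positive radial nonincreasing solution in each of these cases:*

*(i) $s\ge2$, with $\alpha,\beta$ of any sign;*

*(ii) $s<2$, $\alpha,\beta\ge0$ and $p\le2\le q$.*

Up to translation, the symmetry and monotonicity assumed in Theorem 3 are automatic when $\alpha=\beta=0$ [H], and when $\alpha,\beta\ge0$ and $p\le2\le q$ [JL].

### Previous results

* **The conformal case** $\alpha=\beta=0$, $q=p'$. Lieb [Lb] found the extremals, which also settles the unweighted cases $p=2$ and $q=2$. Chen–Li–Ou [CLO] and Li [Li] classified the solutions of (1.4). Stability is due to Bianchi–Egnell [BE], Chen–Frank–Weth [CFW] and Carlen [C].
* **The case $s=2$**, where the radial problem is a system of ODEs. Uniqueness is due to Wang [W] and Hulshof–van der Vorst [HV]; see Chen–Li [CL] for weights. Frank–Kim–Pistoia [FKP] proved nondegeneracy without weights.
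* **The case $\alpha=\beta$, $q=p'$, $s<2$**, where (1.4) reduces to one equation. Uniqueness, nondegeneracy and stability follow from [MN, ADG, DGK].
* **The unweighted system.** A recent preprint of Lu [Lu] proves uniqueness of finite-energy solutions and radial nondegeneracy, by a method based on total positivity of order two. The radial Riesz kernel has this property exactly when $s\ge2$ (Lemma 1). I know [Lu] only from an extract of its abstract, and I claim no priority for the unweighted statements proved there.

Theorem 1 covers all weights and exponents in Lieb's range. In particular it covers the orders $0<s<2$, where total positivity of the kernel fails and the oscillation theory of [FL, FLS] is available only for a single equation. Theorem 2 is an analogue, for all orders and with weights, of the theorem of Figalli–Zhang [FZ] for $\|\nabla u\|_p$.

We do not treat symmetry of extremals for negative $\alpha$ or $\beta$, or extremals for the intermediate inequalities of [DS]. When $s<2$ and $\min(a,b)<1$, we classify the extremals but not all solutions of (1.4).

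### Method

The linearization of (1.4) is a doubly stochastic operator. For $s<2$ its radial kernel increases in the smaller of its two variables. Lemma 3 shows that conjugation by "Hardy's operator minus the identity" removes the top singular value and leaves a positive kernel. The second singular value is therefore simple. We then continue in the parameters to the conformal case, following the strategy of Frank–Lenzmann [FL].

## 2. Reduction to the line

Let $k(r,\rho)$ be the mean of $|re_1-\rho\omega|^{s-d}$ over $\omega\in S^{d-1}$. Put $K(t)=e^{\sigma t}k(e^t,1)$ and $\check K(t)=K(-t)$. Then
$$K(t-y)=e^{\sigma t+\tau y}k(e^t,e^y).$$
For radial $u,v$ put $U(t)=e^{\sigma t}u(e^t)$ and $V(t)=e^{\tau t}v(e^t)$. System (1.4) becomes

$$U=K*V^a,\qquad V=\check K*U^b,\qquad U\in L^q(\mathbb R).\tag{2.1}$$

**Lemma 1.** *We have $K=c_{d,s}\,K_-*K_+$, where $c_{d,s}>0$ and*
$$K_-(t)=e^{\sigma t}(1-e^{2t})^{s/2-1}\mathbf 1_{t<0},\qquad K_+(t)=e^{-\tau t}(1-e^{-2t})^{s/2-1}\mathbf 1_{t>0}.$$
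*Thus $\int Ke^{\eta|t|}dt<\infty$ for $\eta<\min(\sigma,\tau)$, and $K$ depends continuously on $\sigma$ in $L^1$. Moreover:*

*(a) If $s\ge2$, then $K$ is bounded and log-concave, and $-\tau\le K'/K\le\sigma$.*

*(b) If $s<2$, then $k(r,\rho)=k(\rho,r)$ is strictly increasing in $r\in(0,\rho)$, and $K$ is not log-concave.*

*Proof.* With $z=\sigma+i\xi$, the Riesz composition formula gives
$$\int K(t)e^{i\xi t}dt=I(|\cdot|^{z-d})(e_1)=c\,\frac{\Gamma(\frac z2)}{\Gamma(\frac{z+s}2)}\cdot\frac{\Gamma(\frac{d-s-z}2)}{\Gamma(\frac{d-z}2)}.$$
By the beta integral, the two quotients are constant multiples of the transforms of $K_-$ and $K_+$.

If $s\ge2$, then $K_\pm$ are bounded and log-concave, $e^{-\sigma t}K_-$ is nonincreasing, and $e^{\tau t}K_+$ is nondecreasing. These properties pass to the convolution.

If $s<2$, the formula
$$k(e^t,1)=c_{d,s}\int_0^\infty K_+(y)e^{-\sigma y}\big(1-e^{2(t-y)}\big)^{s/2-1}dy\qquad(t<0)$$
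shows that $k(e^t,1)$ increases strictly from a positive limit at $-\infty$. This excludes log-concavity. ∎

Let $\mathcal M_\gamma$ be the convex cone of functions $W\ge0$ such that $e^{-\gamma t}W(t)$ is nonincreasing. If (1.2) holds or $s\ge2$, then

$$K*\mathcal M_{a\tau}\subset\mathcal M_\sigma,\qquad\check K*\mathcal M_{b\sigma}\subset\mathcal M_\tau.\tag{2.2}$$

Under (1.2), this holds because $I$ and multiplication by the weights preserve nonnegative radial nonincreasing functions. For $s\ge2$ it follows from Lemma 1(a). In both cases convolution with $K$ maps $L^p$ to $L^q$, by (1.3) or by Young's inequality. We also record that

$$U(t)\le e^\sigma\|U\|_{L^q(t-1,t)}\qquad\text{for }U\in\mathcal M_\sigma.\tag{2.3}$$

The system is symmetric under $(u,q,\beta)\leftrightarrow(v,p',\alpha)$. Since $ab>1$, **we may assume $b>1$ in Sections 4 and 5.**

Fix $d$ and $s$. Call $\omega=(1/p,1/q,\sigma)$ *admissible* if $1<p<q<\infty$, $q>2$, $0<\sigma<d-s$, and, when $s<2$, condition (1.2) holds. The admissible set is convex. It contains the conformal point $q=p'=2d/(d-s)$, $\sigma=(d-s)/2$.

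## 3. Doubly stochastic operators

Write $\lambda_1\ge\lambda_2\ge\cdots$ for the singular values of a compact operator. By the Perron–Frobenius theorem, if the operator has an a.e. positive kernel, then $\lambda_1$ is simple and has positive singular functions.

Let $\mu,\nu$ be probability measures, and let $\kappa>0$ satisfy
$$\int\kappa(t,y)\,d\nu(y)=1,\qquad\int\kappa(t,y)\,d\mu(t)=1\qquad\text{a.e.}$$
We call $Pg(t)=\int\kappa(t,y)g(y)\,d\nu(y)$ *doubly stochastic*. Both $P$ and $P^*$ are contractions on every $L^\ell$. They preserve constants and map the mean-zero subspaces $L^2_0$ into each other.

**Lemma 2.** *Suppose $P:L^p(\nu)\to L^q(\mu)$ is bounded for some $1<p<q<\infty$. Then $P:L^\ell(\nu)\to L^\ell(\mu)$ is compact for $1<\ell<\infty$. An eigenfunction of $PP^*$ or $P^*P$ with nonzero eigenvalue that lies in one such $L^\ell$ lies in all of them.*

*Proof.* The operator $P_n$ with kernel $\min(\kappa,n)$ is compact on $L^\ell$. The operators $P-P_n$ are uniformly bounded from $L^1$ to $L^1$, from $L^\infty$ to $L^\infty$, and from $L^p$ to $L^q$. They tend to zero in norm from $L^\infty$ to $L^1$. The point $(1/\ell,1/\ell)$ is interior to the convex hull of the four corresponding points. By Riesz–Thorin, $P_n\to P$ in norm on $L^\ell$.

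Interpolation also gives $P:L^\ell\to L^{\ell+\varepsilon}$, with $\varepsilon>0$ locally uniform in $\ell$. Iterating proves the last claim. ∎

**Lemma 3 (key lemma).** *Let $\mu,\nu$ have positive densities on $\mathbb R$, and let $P$ be doubly stochastic and compact on $L^2$. Suppose that $\kappa(\cdot,y)$ is strictly increasing on $(-\infty,y)$ and $\kappa(t,\cdot)$ is strictly increasing on $(-\infty,t)$. Then $\lambda_2(P)>\lambda_3(P)$.*

*Proof.* Let $M,N$ be the distribution functions of $\mu,\nu$, and put
$$H_\mu f(t)=\frac1{M(t)}\int_{-\infty}^tf\,d\mu,\qquad D_\mu=H_\mu-1.$$
In the variable $x=M(t)$, the operator $H_\mu$ is Hardy's operator on $L^2(0,1)$. Both $H_\mu H_\mu^*$ and $H_\mu+H_\mu^*$ have kernel $1/\max(x,x')$. Hence $D_\mu D_\mu^*=1$. The null space of $D_\mu$ consists of the constants, so $D_\mu:L^2_0(\mu)\to L^2(\mu)$ is unitary. The same holds for $D_\nu$.

It follows that $S=D_\mu PD_\nu^*$ has singular values $\lambda_2(P),\lambda_3(P),\dots$. It suffices to show that its kernel is positive a.e.

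The operator $S$ is a signed sum of four bounded operators with nonnegative kernels, so we may compute its kernel by Tonelli's theorem. The kernel of $PD_\nu^*$ is
$$\varphi(t,y)=\frac1{N(y)}\int_{-\infty}^y\kappa(t,\cdot)\,d\nu-\kappa(t,y)=\frac1{N(y)}\Big(1-\int_y^\infty\kappa(t,\cdot)\,d\nu\Big)-\kappa(t,y).$$
The last expression is strictly decreasing in $t\in(-\infty,y)$. Therefore
$$S(t,y)=\frac1{M(t)}\int_{-\infty}^t\big(\varphi(t',y)-\varphi(t,y)\big)\,d\mu(t')>0\qquad\text{for a.e. }t<y.$$
The same argument for $S^*=D_\nu P^*D_\mu^*$ gives positivity for a.e. $y<t$. ∎

## 4. Profiles and their linearization

Let $X=C_0(\mathbb R)$ with the supremum norm $\|\cdot\|$. For admissible $\omega$ define
$$\Phi_\omega(U)=K*\big(\check K*|U|^b\big)^a .$$
A *profile* is a nonzero fixed point of $\Phi_\omega$ in $X\cap\mathcal M_\sigma$. Profiles are positive. By (2.1) and (2.3), every positive radial nonincreasing solution of (1.4) gives a profile.

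The exponent $a$ may be less than one. As in [H], we handle this by viewing $(\check K*|U|^b)^a$ as a norm raised to the power $ab>1$.

**Lemma 4.** *The map $\Phi_\omega$ is Fréchet differentiable on $X\setminus\{0\}$. Its derivative is compact. Both $\Phi_\omega(U)$ and $\Phi_\omega'(U)$ are jointly norm-continuous in $(\omega,U)$.*

*Proof.* Put $V=\check K*|U|^b>0$. The pointwise derivative of $V^a$ in the direction $\phi$ is
$$E_U\phi=ab\,V^{a-1}\,\check K*\big(|U|^{b-1}\operatorname{sgn}(U)\,\phi\big).$$
Hölder's inequality gives $|E_U\phi|\le ab\|K\|_1^{1/b}V^{a-1/b}\|\phi\|$, and $a-1/b>0$.

For $(\omega,U)$ near a given pair, this bound is uniformly small outside a large compact interval. On that interval $V$ is bounded below. Hence $E_U$ is jointly norm-continuous, and integration along segments gives Fréchet differentiability.

The functions $K*E_U\phi$ with $\|\phi\|\le1$ are uniformly equicontinuous and dominated by $CK*V^{a-1/b}\in X$. This gives compactness. ∎

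**Lemma 5.** *Let $U$ be a profile, $V=\check K*U^b$, and $L=\Phi_\omega'(U)$. Then $U,V$ decay exponentially and are $C^1$. Moreover $U'\in X$, $LU'=U'$ and $LU=ab\,U$.*

*Proof.* Take $0<b\eta<\min(\sigma,\tau)$. Put $w=\max(e^{-\eta|t|},\varepsilon)$ and $A=\sup U/w$. Since $w(t+y)\le e^{\eta|y|}w(t)$, we have $V^{1/b}\le CAw$. Given $\delta>0$, we have $V^{a-1/b}\le\delta$ outside a compact interval. Hence $V^a\le(C\delta A+C_\delta)w$, and so $A\le C'(C\delta A+C_\delta)$. The constants do not depend on $\varepsilon$. Choosing $\delta$ small and letting $\varepsilon\to0$ proves the decay.

Next put $\varepsilon_h=\|U(\cdot+h)-U\|$ and $\phi_h=(U(\cdot+h)-U)/\varepsilon_h$. Translates of $U$ are fixed points, so $\phi_h-L\phi_h\to0$ as $h\downarrow0$. By compactness of $L$, along a sequence $\phi_h\to\phi$ in $X$, with $L\phi=\phi\ne0$. Also $(\varepsilon_h/h)\phi_h\to U'$ in distributions. Thus $U'$ is a multiple of $\phi$.

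Finally, $V\in C^1$ because $b>1$, and $LU=abU$ by homogeneity. ∎

For a profile put $m=\int U^q=\int V^{p'}$, $d\mu=U^qdt/m$ and $d\nu=V^{p'}dt/m$. The operator
$$Pg=\frac{K*(V^ag)}U,\qquad\text{with adjoint}\qquad P^*f=\frac{\check K*(U^bf)}V,$$
is doubly stochastic. Its kernel is

$$\kappa(t,y)=\frac{m\,k(e^t,e^y)}{u(e^t)\,v(e^y)}.\tag{4.1}$$

It maps $L^p(\nu)$ to $L^q(\mu)$, so Lemma 2 applies.

The map $j\phi=\phi/U$ from $X$ to $L^2(\mu)$ is bounded and injective, with dense range. It satisfies $jL=ab\,PP^*j$. Thus $j$ intertwines the finite-rank Riesz projections of these two compact operators and maps their ranges bijectively onto each other. Consequently:

$$\text{the nonzero eigenvalues of $L$, with algebraic multiplicity, are the nonzero }ab\,\lambda_i(P)^2.\tag{4.2}$$

The function $U'/U\in L^2_0(\mu)$ is an eigenfunction of $PP^*$ with eigenvalue $1/(ab)$. Hence $\lambda_2(P)\ge(ab)^{-1/2}$. Call the profile *stable* if $\lambda_2(P)=(ab)^{-1/2}$.

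**Proposition 6.** *Every profile satisfies $\lambda_2(P)>\lambda_3(P)$. If $s\ge2$, every profile is stable.*

*Proof.* Let $s<2$. Since $u,v$ are nonincreasing, (4.1) and Lemma 1(b) verify the hypothesis of Lemma 3.

Let $s\ge2$. We use the classical fact that log-concave kernels preserve monotonicity; see [XZZ] for a similar use with the Choquard equation. Let $\mathcal D$ be the closed cone of nonincreasing functions in $L^2_0(\mu)$. Its span is dense. Put $A=\lambda_2(P)^{-2}PP^*$ on $L^2_0(\mu)$. For nonzero $f,\tilde f\in\mathcal D$ we have three facts.

1. $\langle f,\tilde f\rangle>0$. This is Chebyshev's covariance inequality.
2. $Af$ is locally Lipschitz and $(Af)'<0$ a.e. Indeed, since $K'/K$ is bounded, we may differentiate under the integral. We find that $(Pg)'(t)$ is the covariance of $g(y)$ and $(K'/K)(t-y)$ under $\kappa(t,y)d\nu(y)$. The second function is nondecreasing and nonconstant in $y$. So the covariance is negative when $g$ is nonincreasing and nonconstant. The same argument applies to $P^*$.
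3. $\langle f,U'/U\rangle=(qm)^{-1}\int U^q\,d(-f)>0$, by Fubini's theorem.

Let $E=\ker(A-1)$. The orthogonal projection onto $E$ is $\lim A^n$, so it preserves $\mathcal D$. Hence $E\cap\mathcal D$ spans the finite-dimensional space $E$. Choose $0\ne f_*\in E\cap\mathcal D$. By fact 3, $f_*$ is not orthogonal to $U'/U$, so their eigenvalues agree. This proves stability.

Any $f\in E$ is a difference of elements of $\mathcal D$. Take its Jordan decomposition $f=f_1-f_2$, with $f_i\in\mathcal D$ and $df_1\perp df_2$. Since also $f=Af_1-Af_2$, minimality of this decomposition gives $Af_1-f_1\in\mathcal D$. This function is orthogonal to $f_*$, so it vanishes by fact 1. Thus $f_1,f_2\in E$.

By fact 2 and $df_1\perp df_2$, one of $f_1,f_2$ is zero. Therefore $E\subset\mathcal D\cup(-\mathcal D)$, and fact 1 forces $\dim E=1$. ∎

The next proposition is needed only for Theorem 3(ii). The idea of comparing solutions at all relative scales is taken from [Lu].

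**Proposition 7.** *If $s<2$ and $a\ge1$, every profile is stable.*

*Proof.* For $h\ge0$ put
$$A_h=a\int_0^1\big(\xi V(\cdot+h)+(1-\xi)V\big)^{a-1}d\xi,\qquad B_h=b\int_0^1\big(\xi U(\cdot+h)+(1-\xi)U\big)^{b-1}d\xi .$$
The operator $S_hg=B_h^{1/2}K*(A_h^{1/2}g)$ is compact on $L^2(\mathbb R)$, because $A_h$ is bounded and $B_h\in X$. It is norm-continuous in $h$.

Write its positive normalized top singular functions as $B_h^{1/2}\phi$ and $A_h^{1/2}\psi$. They are limits of the power iteration started at $A_h^{1/2}V$. Since $A_h\in\mathcal M_{(a-1)\tau}$ and $B_h\in\mathcal M_{(b-1)\sigma}$, (2.2) gives $\phi\in\mathcal M_\sigma$ and $\psi\in\mathcal M_\tau$. So Lemma 3 applies to the measures $B_h\phi^2dt$, $A_h\psi^2dt$ and the kernel $K(t-y)/(\lambda_1(S_h)\phi(t)\psi(y))$. It gives $\lambda_2(S_h)>\lambda_3(S_h)$.

Let $h>0$. Subtracting (2.1) from its translate shows that $1$ is a singular value of $S_h$, with singular function $B_h^{1/2}(U(\cdot+h)-U)$. This function changes sign, so $1<\lambda_1(S_h)$. Hence
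$$\{h>0:\lambda_2(S_h)=1\}=\{h>0:\lambda_3(S_h)<1\},$$
and this set is both open and closed in $(0,\infty)$.

We show that it contains all large $h$. The operator $Q=S_0/\sqrt{ab}$ is unitarily equivalent to $P$. So it is the sum of a rank-one operator and a compact operator $R$ with $\|R\|<1$. Let a superscript $(h)$ denote conjugation by translation. As $h\to\infty$,
$$B_h^{1/2}-U^{(b-1)/2}-U(\cdot+h)^{(b-1)/2}\to0\quad\text{uniformly},$$
because $\min(U,U(\cdot+h))\to0$ uniformly. The analogous statement holds for $A_h$ if $a>1$, and $A_h=1$ if $a=1$. The cross terms tend to zero since $K\in L^1$. Thus $\|S_h-Q-Q^{(h)}\|\to0$.

Approximating $R$ in norm by $\mathbf 1_{[-n,n]}R\mathbf 1_{[-n,n]}$ shows that $\|R+R^{(h)}\|\to\|R\|$. So $\lambda_3(S_h)<1$ for large $h$.

Therefore $\lambda_2(S_h)=1$ for all $h>0$. Letting $h\to0$ gives $\sqrt{ab}\,\lambda_2(P)=1$. ∎

## 5. Continuation to the conformal case

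**Proposition 8.** *For each admissible $\omega$ there is at most one stable profile up to translation.*

*Proof.* Let $\Gamma$ be the segment joining the given parameter to the conformal point. All parameters below lie in $\Gamma$.

**Step 1: stability is an open and closed condition.** By (4.2), a profile is stable if and only if $L$ has at most one eigenvalue in $(1,\infty)$. By Proposition 6, this holds if and only if $L$ has at most two eigenvalues in $[1,\infty)$. Eigenvalues are counted with multiplicity. Among pairs $(\omega,U)$ with $U$ a profile, the first condition is closed and the second is open, by Lemma 4.

**Step 2: stable profiles are compact modulo translation.** Constants in this step are uniform on $\Gamma$. We have $U\ge e^{-2\sigma}U(t)$ on $[t-2,t]$, so the equation gives $U(t)\ge cU(t)^{ab}$. It also gives $\|U\|\le C\|U\|^{ab}$. Hence $c\le\|U\|\le C$ and $\|V\|\le C$. Furthermore
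$$\|U(\cdot+h)-U\|\le C\|K(\cdot+h)-K\|_1 .$$

Regard $(t,y)$ as random variables with joint density $U^b(t)K(t-y)V^a(y)/m$. The marginals are $\mu$ and $\nu$, which have finite variance by Lemma 5. Stability bounds the correlation of $t$ and $y$ by $(ab)^{-1/2}$. Therefore
$$\big(1-(ab)^{-1/2}\big)(\operatorname{Var}t+\operatorname{Var}y)\le\mathbb E(t-y)^2\le\frac1m\|t^2K\|_1\|U^b\|_{q'}\|V^a\|_q\le C.$$
The last step uses $\|U^b\|_{q'}^{q'}=m$ and $\|V^a\|_q^q\le\|V^a\|^{q-p}m$.

Translate so that $\mu$ has mean zero. By Chebyshev's inequality, half of its mass lies in a fixed interval, so $m\le C$. Hence $\int t^2U^q\,dt\le C$, and (2.3) gives $U(t)\le C|t|^{-2/q}$ for $|t|\ge2$. By Arzelà–Ascoli and Step 1, any sequence of stable pairs has, after translations, a subsequence converging to a stable pair.

For the next two steps, fix a stable pair $(\omega_0,U_0)$ with linearization $L$. Choose $\chi_0,\chi_1\in C_c^\infty$ with $\int\chi_iU_0^{(j)}=\delta_{ij}$ for $i,j\in\{0,1\}$. Put
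$$Y=\Big\{\phi\in X:\int\chi_0\phi=\int\chi_1\phi=0\Big\}.$$
The implicit function theorem gives $C^1$ functions $c(W),h(W)$, defined for $W$ near $U_0$, with $c(U_0)=1$ and $h(U_0)=0$, such that
$$\mathcal N(W):=c(W)\,W(\cdot+h(W))\in U_0+Y .$$

**Step 3: local uniqueness.** Suppose that $U_n,\tilde U_n\to U_0$ are profiles for the same parameters $\omega_n\to\omega_0$, and are not translates of each other. After translating them by $h(U_n)$ and $h(\tilde U_n)$, both are orthogonal to $\chi_1$. By Lemma 4, their normalized differences $\phi_n$ satisfy $\phi_n-L\phi_n\to0$. A subsequence converges to a nonzero $\phi\in\ker(L-1)=\mathbb RU_0'$ with $\int\chi_1\phi=0$. This is impossible.

**Step 4: local existence.** We must find nearby fixed points that remain in $\mathcal M_\sigma$. Let $\Pi$ be the projection onto $Y$ along $Z=\operatorname{span}(U_0,U_0')$. The operator $\Pi L|_Y$ represents $L$ on $X/Z$. By (4.2) and Proposition 6, its spectral radius is less than one. Choose an equivalent norm $|\cdot|$ on $Y$ in which it is a strict contraction.

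For small $\phi\in Y$ put $\Theta_\omega(\phi)=\mathcal N(\Phi_\omega(U_0+\phi))-U_0$. By Lemma 4, as $(\omega,\phi)\to(\omega_0,0)$,
$$\Phi_\omega(U_0+\phi)=U_0+L\phi+e,\qquad\|e\|\le\|\Phi_\omega(U_0)-U_0\|+o(1)\|\phi\|.$$
The corresponding values of $c-1$ and $h$ are $O(\|\phi\|+\|e\|)$. Since $U_0'\in X$ and $L$ maps the unit ball to a uniformly equicontinuous set,
$$\Theta_\omega(\phi)=(c-1)U_0+hU_0'+L\phi+O(\|e\|)+o(1)\|\phi\| .$$
Applying $\Pi$ removes the first two terms. So for each small $\varepsilon$, and all $\omega$ close enough to $\omega_0$, the map $\Theta_\omega$ preserves the ball $|\phi|\le\varepsilon$. By (2.2), it preserves the closed convex set
$$\mathcal B=\{\phi\in Y:\ |\phi|\le\varepsilon,\ U_0+\phi\in\mathcal M_\sigma\}.$$
This set is nonempty, since it contains $\mathcal N(U_0^{\sigma/\sigma_0})-U_0$.

We apply Darbo's theorem: a continuous self-map of a nonempty closed bounded convex set has a fixed point if it multiplies Kuratowski's measure of noncompactness by at most a constant less than one. Here $L$ is compact, and we may assume that $\Phi_\omega-L$ is $\frac18$-Lipschitz on $U_0+\mathcal B$. The map $\mathcal N$ sends a set within distance $r$ of a finite set to one within distance $2r$ of a compact set. So $\Theta_\omega$ multiplies the measure by at most $4\cdot\frac18$, and it has a fixed point.

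After multiplication by a constant close to one, we obtain $U\in X\cap\mathcal M_\sigma$, within $O(\varepsilon)$ of $U_0$, with $\Phi_\omega(U)=U(\cdot-h)$ for some $h$. The decay argument of Lemma 5 applies to this equation too. With $V=\check K*U^b$, Fubini's theorem and Hölder's inequality give
$$\int V^{p'}=\int U^b\,U(\cdot-h)\le\int U^q=\int V^a\,V(\cdot-h)\le\int V^{p'}.$$
Equality in Hölder's inequality forces $U(\cdot-h)=U$. So $U$ is a profile, and it is stable by Step 1.

**Step 5: counting.** Let $n(\omega)$ be the number of stable profiles modulo translation. By Steps 2 and 3, $n$ is finite and upper semicontinuous. Distinct translation classes are at positive distance in $X$, so Step 4 makes $n$ lower semicontinuous. Hence $n$ is constant on $\Gamma$.

At the conformal point, $a=b$ and $K_-=\check K_+$. Thus $K$ is even and positive definite. With $W=U^a-V^a$,
$$0\le\int(U-V)W=-\int W\,(K*W)\le0 .$$
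So $U=V$, and $u\in L^{2d/(d-s)}$ solves $u=I(u^{(d+s)/(d-s)})$. By [CLO, Li], every positive solution in this space has the form
$$u(x)=c(d,s)\Big(\frac{\rho}{\rho^2+|x-x_0|^2}\Big)^{(d-s)/2}.$$
The radial ones are dilates of each other. Hence $n\le1$. ∎

## 6. Proofs of Theorems 1 and 3

**Theorem 3** follows from Propositions 6, 7 and 8, since $p\le2\le q$ means $a,b\ge1$.

**Theorem 1(i).** Normalize an extremal as in (1.4). Extremality gives $\|Pg\|_{L^q(\mu)}\le\|g\|_{L^p(\nu)}$ for all $g$. Insert $1+\varepsilon g$, with $g$ bounded and of mean zero. Expansion to second order gives
$$(q-1)\|Pg\|_2^2\le(p-1)\|g\|_2^2 .$$
Since $(p-1)/(q-1)=1/(ab)$, the profile is stable. This condition is unaffected by interchanging $u$ and $v$. Proposition 8 now applies.

**Theorem 1(ii).** From now on $\mu$ and $\nu$ denote the probability measures on $\mathbb R^d$ proportional to $|x|^{-\beta q}u^q\,dx$ and $|x|^{-\alpha p'}v^{p'}dx$. Put
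$$\mathbf Pg=u^{-1}I\big(|x|^{-\alpha p'}v^ag\big).$$
This operator is doubly stochastic, has norm one from $L^p(\nu)$ to $L^q(\mu)$, and agrees with $P$ on radial functions. The functions $F=\phi/u$ and $G=\psi/v$ satisfy

$$F=a\mathbf PG,\qquad G=b\mathbf P^*F.\tag{6.1}$$

They lie in $L^2$ by Lemma 2. By stability and Proposition 6, the radial solutions of (6.1) are the multiples of $(U'/U,V'/V)$. This is the dilation mode.

Fix a unit vector $e$. Let $\Omega=\{x\cdot e>0\}$, and let $y^*$ be the reflection of $y$ in $\partial\Omega$. On functions odd under this reflection, $I$ acts on $\Omega$ through a positive multiple of the positive kernel
$$|x-y|^{s-d}-|x-y^*|^{s-d}.$$
Let $\mathbf P_e$ be the corresponding form of $\mathbf P$, with kernel $\kappa_e>0$. Put $\xi=-\partial_eu/u$, $\zeta=-\partial_ev/v$ and $\eta=x\cdot e/|x|^2$. Then, a.e. on $\Omega$,

$$\xi=\mathbf P_e(a\zeta+\alpha p'\eta),\qquad\zeta=\mathbf P_e^*(b\xi+\beta q\,\eta).\tag{6.2}$$

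To justify this, write each source term in (1.4) as a positive superposition of indicators of centered balls. For each ball the differentiation formula is the divergence theorem. All terms are nonnegative on $\Omega$, so Tonelli's theorem applies. In particular $\xi,\zeta>0$ a.e. on $\Omega$.

Let $(F,G)$ be an odd $L^2$ solution of (6.1). With all integrals over $\Omega$, we have $\langle F,\mathbf P_eG\rangle=\|F\|_2^2/a=\|G\|_2^2/b$. Therefore
$$\iint\kappa_e\,\xi(x)\zeta(y)\Big(\frac{F(x)}{\xi(x)}-\frac{G(y)}{\zeta(y)}\Big)^2d\mu\,d\nu=\int F^2\Big(\frac{\mathbf P_e\zeta}\xi-\frac1a\Big)d\mu+\int G^2\Big(\frac{\mathbf P_e^*\xi}\zeta-\frac1b\Big)d\nu .$$
The right side is at most zero by (6.2). So $(F,G)=c(\xi,\zeta)$, and $c=0$ unless $\alpha=\beta=0$.

The solution space of (6.1) is invariant under $O(d)$. If it contains no nonzero odd solution for any $e$, all solutions are radial. Otherwise $\alpha=\beta=0$, and the space contains all the translation modes. A solution orthogonal to these has zero odd part for every $e$, so it is radial. ∎

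## 7. Proof of Theorem 2

Write $J_\gamma(x)=|x|^\gamma\operatorname{sgn}x$, and define $\Psi(f)=J_aT^*J_bTf$ on $L^p$. This map is odd, homogeneous of degree $ab$, and commutes with $\mathcal G$. It satisfies
$$\Psi(f_0)=f_0,\qquad\Psi(f_0g)=f_0\,J_a\mathbf P^*J_b\mathbf Pg,\qquad\|f_0g\|_p=\|f_0\|_p\|g\|_{L^p(\nu)}.$$
We show that the deficit controls the failure of $f$ to be a fixed point, and that this failure controls the distance to $\mathcal E$.

**Step 1: $\Psi$ is Fréchet differentiable at $f_0$.** Let $\varepsilon=\|g\|_{L^p(\nu)}\le1$. Put
$$x=\mathbf Pg,\qquad y=J_b(1+x)-1,\qquad z=\mathbf P^*y,\qquad R_\gamma(t)=J_\gamma(1+t)-1-\gamma t .$$
Then $\|x\|_q\le\varepsilon$. We must estimate
$$\mathrm{Err}:=J_a(1+z)-1-ab\,\mathbf P^*x=R_a(z)+a\mathbf P^*R_b(x).$$
Fix $1<\ell\le\min(2,ab,q/p)$, with $\ell\le b$ if $b>1$.

Suppose $b\le1$, so that $a>1$. Then
$$|y|\lesssim\min(|x|,|x|^b),\qquad|R_b(x)|\lesssim|x|^\ell,\qquad|R_a(z)|\lesssim|z|^\ell+|z|^a .$$
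We have $\|z\|_{\ell p}\lesssim\|x\|_{\ell p}\le\varepsilon$ and $\|z\|_{ap}=\|z\|_{p'}\le\|y\|_{q'}\lesssim\varepsilon^b$. Hence $\|\mathrm{Err}\|_p\lesssim\varepsilon^\ell$.

Suppose $b>1$. Put $w=(\mathbf P^*|x|^b)^{1/b}$, so that $\|w\|_{abp}=\|w\|_{bp'}\le\varepsilon$. Where $w\le1$, Jensen's inequality gives $|z|\lesssim w$ and $|\mathbf P^*R_b(x)|\lesssim w^\ell$, so $|\mathrm{Err}|\lesssim w^\ell$. Where $w>1$, we have $|z|\lesssim w^b$, and the first expression for $\mathrm{Err}$ gives $|\mathrm{Err}|\lesssim w^{ab}$. Again $\|\mathrm{Err}\|_p\lesssim\varepsilon^\ell$.

Thus $\Lambda=\Psi'(f_0)$ exists, and $\Lambda(f_0g)=ab\,f_0\,\mathbf P^*\mathbf Pg$. It is compact by Lemma 2.

**Step 2: a local estimate.** By Lemma 2 and Theorem 1(ii), $\ker(\Lambda-1)$ lies in the span of $x\cdot\nabla f_0+(d/p)f_0$ and, if $\alpha=\beta=0$, the functions $\partial_jf_0$.

The first function equals $af_0V'/V$, which lies in $L^p$ by Lemma 2. In the unweighted case $f_0$ is smooth [H] and $|\nabla f_0|=|x\cdot\nabla f_0|/|x|$, so the others lie in $L^p$ too. Hence $\mathcal Gf_0$ is a finite-dimensional $C^1$ submanifold of $L^p$. Its tangent space at $f_0$ contains $\ker(\Lambda-1)$.

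We claim that

$$\operatorname{dist}(f,\mathcal Gf_0)\le C\|f-\Psi(f)\|_p\quad\text{whenever the left side is small.}\tag{7.1}$$

Otherwise there are $f_n$ with $0<d_n=\operatorname{dist}(f_n,\mathcal Gf_0)\to0$ and $\|f_n-\Psi(f_n)\|_p=o(d_n)$. After applying symmetries, $f_n=f_0+d_n\varphi_n$ with $\|\varphi_n\|_p\le2$. Step 1 gives $\varphi_n-\Lambda\varphi_n\to0$. By compactness, a subsequence of $\varphi_n$ converges to a tangent vector. This gives $d_n=o(d_n)$, a contradiction.

**Step 3: the deficit.** We use uniform convexity, in the spirit of [C]. Let $\|f\|_p=1$, with $\delta=\mathcal C-\|Tf\|_q$ small. Define the unit vectors
$$g=\frac{J_b(Tf)}{\|Tf\|_q^b}\in L^{q'},\qquad\tilde f=\frac{J_a(T^*g)}{\|T^*g\|_{p'}^a}\in L^p .$$
We have $\mathcal C-\delta=\langle f,T^*g\rangle\le\|T^*g\|_{p'}\le\mathcal C$. Testing against $T^*g$ gives $\|(f+\tilde f)/2\|_p\ge1-\delta/(2\mathcal C)$. The modulus of convexity of $L^p$ is of power type $\max(2,p)$. Hence

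$$\|f-\tilde f\|_p^{\max(2,p)}\lesssim\delta.\tag{7.2}$$

Also $\Psi(f)=(\mathcal C^{ab+a}+O(\delta))\tilde f$. The number $n_0=\|f_0\|_p$ satisfies $n_0^{ab}\mathcal C^{ab+a}=n_0$. Therefore

$$\|n_0f-\Psi(n_0f)\|_p^{\max(2,p)}\lesssim\delta.\tag{7.3}$$

**Step 4: compactness.** Every normalized maximizing sequence $f_n$ has, after applying symmetries, a subsequence converging in $L^p$. For $\alpha=\beta=0$ this is a theorem of Lions [Ls].

Suppose $\alpha+\beta>0$, so that $1/p-1/q<s/d$. Let $A_i=\{2^i\le|x|<2^{i+1}\}$. Each block $\mathbf 1_{A_i}T\mathbf 1_{A_j}:L^p\to L^q$ is compact, by Young's inequality and truncation of the singularity. Its norm is at most $C2^{-\min(\sigma,\tau)|i-j|}$. Thus $\mathbf 1_{A_i}T$ and $\mathbf 1_{A_i}T^*$ are compact, and
$$\|Tf_n\|_q^q\le\sup_i\|Tf_n\|_{L^q(A_i)}^{q-p}\sum_i\|Tf_n\|_{L^q(A_i)}^p\lesssim\sup_i\|Tf_n\|_{L^q(A_i)}^{q-p}.$$

After dilations and passage to a subsequence, $Tf_n$ therefore converges a.e. to a nonzero limit. The unit vectors $g_n$ of Step 3 converge a.e. and weakly to some $g\ne0$. We may also assume that $T^*g_n\to T^*g$ a.e. Since $\|T^*g_n\|_{p'}\to\mathcal C$, the Brezis–Lieb lemma gives
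$$1\le\vartheta^{p'/q'}+(1-\vartheta)^{p'/q'},\qquad\vartheta=\|g\|_{q'}^{q'}\in(0,1].$$
As $p'>q'$, this forces $\vartheta=1$. Hence $g_n$ converges in norm. So does $\tilde f_n$, and by (7.2) so does $f_n$.

**Conclusion.** By Step 4 and Theorem 1(i), if $\delta$ is small then $n_0f$ is close to $\pm\mathcal Gf_0$. Then (7.1) and (7.3) give the inequality. For $\delta$ bounded below it is trivial, since $\operatorname{dist}(f,\mathcal E)\le1$.

It remains to show that the exponent is optimal. First take $f_0(1+\varepsilon g)$, with $g$ bounded and $f_0g$ not tangent to $\mathcal E$. After normalization its distance to $\mathcal E$ is at least $c\varepsilon$, and its deficit is $O(\varepsilon^2)$.

Next take $f_0+\varepsilon\rho^{d/p}f_0(\rho\,\cdot)$ and let $\rho\to\infty$. The two terms separate, so the normalized deficit is $O(\varepsilon^p)$. The distance is at least $c\varepsilon$, because one extremal cannot carry mass at both scales. Thus no exponent below $\max(2,p)$ is possible. ∎
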